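\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.54cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\amb}{\operatorname{amb}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Finding Arbitrary Induced Subgraphs Faster than $2^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Whether an $n$-vertex graph $G$ has an induced subgraph isomorphic to a given pattern $F$ can be decided in time $2^{n+o(n)}$ by trying all vertex subsets. Exponentially faster algorithms were known only in restricted cases, such as patterns of small treewidth. We break this barrier for all patterns. There is an absolute constant $\eps>0$ such that the induced copies of $F$ in $G$ can be counted deterministically in time $\cO((2-\eps)^n)$. Within the same time one can find a maximum common induced subgraph of two arbitrary $n$-vertex graphs. We also show that for every $\delta>0$, after preprocessing $G$ exponentially faster than $2^n$, the induced copies of any pattern can be counted in time $\cO(2^{\delta n})$. The main tool is a decomposition theorem for graphs whose vertices are told apart by their neighborhoods in a small set.
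\end{abstract}

\section{Introduction}

In the \textsc{Induced Subgraph Isomorphism} problem we are given a host graph $G$ on $n$ vertices and a pattern graph $F$, and we ask whether some induced subgraph of $G$ is isomorphic to $F$. Particular choices of $F$ give \textsc{Clique}, \textsc{Independent Set}, \textsc{Induced Matching} and \textsc{Longest Induced Path}. A further generalization is \textsc{Maximum Common Induced Subgraph}, which asks for a largest graph that is an induced subgraph of each of two given graphs. Both problems have been studied since the 1970s \cite{Levi73}; see \cite{AbuKhzamBS17,KoanaKO26} for their parameterized complexity and their applications.

Since canonical forms of graphs can be computed in subexponential time \cite{BabaiL83,Babai19}, both problems can be solved in time $2^{n+o(n)}$ by listing the canonical forms of all induced subgraphs of the input graphs. The basic question about such a problem is whether exhaustive search can be beaten by an exponential factor. For \textsc{Independent Set} the answer has long been known to be positive \cite{TarjanT77}. Fomin and Villanger \cite{FominV10} used potential maximal cliques to solve \textsc{Induced Subgraph Isomorphism} in time $1.734601^n\cdot n^{\cO(t)}$ for patterns of treewidth $t$. This beats $2^n$ when $t=o(n/\log n)$, but it says nothing about patterns of linear treewidth, which include almost all cubic graphs on $n/2$ vertices. Later work broke the $2^n$ barrier for finding a largest induced subgraph that is planar \cite{FominTV11}, $d$-degenerate \cite{PilipczukP12}, chordal or interval \cite{BliznetsFPV16}, or of bounded treewidth with a property expressible in CMSO \cite{FominTV15}. Each of these algorithms relies on the structure of the graphs it looks for. To our knowledge, no bound of the form $(2-\eps)^n$ was known for arbitrary patterns, or for \textsc{Maximum Common Induced Subgraph} in general graphs. For the non-induced version of the problem, even time $2^{o(n\log n)}$ is impossible under the Exponential Time Hypothesis \cite{CyganFGKMPS17}.

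We show that no assumption on the pattern is needed. All our algorithms are deterministic.

\begin{itemize}
\item There is an absolute constant $\eps>0$ such that, given an $n$-vertex graph $G$ and any graph $F$, the induced copies of $F$ in $G$ can be counted in time $\cO((2-\eps)^n)$ (Section~\ref{sec:isi}).
\end{itemize}
In fact, almost all of the work can be done before the pattern is known.
\begin{itemize}
\item For every $\delta>0$ there is $\eps>0$ such that an $n$-vertex graph $G$ can be preprocessed in time $\cO((2-\eps)^n)$, after which the induced copies of any given graph in $G$ can be counted in time $\cO(2^{\delta n})$ (Section~\ref{sec:isi}).
\end{itemize}
Hence the barrier is also broken for a whole list of $c^n$ patterns, for every $c<2$. This yields algorithms for finding a maximum induced subgraph in graph classes about which we know only that they are small and can be generated. The preprocessing also lets us handle the case in which the pattern is not given at all.
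\begin{itemize}
\item There is an absolute constant $\eps>0$ such that a maximum common induced subgraph of two graphs with at most $n$ vertices each can be found in time $\cO((2-\eps)^n)$ (Section~\ref{sec:mcis}).
\end{itemize}
The constants $\eps$ given by our proofs are extremely small, and we do not try to optimize them. For patterns of small treewidth the algorithm of \cite{FominV10} remains much faster.

Our approach distinguishes two kinds of patterns. A set $T$ of vertices of $F$ is \emph{locating} if the vertices outside $T$ have pairwise different neighborhoods in $T$. Suppose first that $F$ has no small locating set. Then a short branching procedure in $G$ either finds that the solution is very atypical, or finds linearly many pairs of vertices with almost equal neighborhoods. Exchanging vertices within these pairs shows that exhaustive search meets the same graph exponentially many times (Section~\ref{sec:nolocating}).

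Suppose now that $F$ has a small locating set $T$. We can afford to guess the image of $T$ in $G$ as a set. We cannot afford to guess the bijection onto this set, because there may be $2^{\Omega(n\log n)}$ candidates. This is the main difficulty. For example, if $F$ is obtained from a graph of large constant average degree by subdividing every edge once, then the original vertices form a small locating set, and this set induces no edges. We prove that one can always fix the images of a small set of vertices, at a cost of $2^{\beta n}$ guesses for an arbitrarily small $\beta>0$, so that $F$ falls apart. One part consists of uniquely identified vertices, all other parts are small, and the edges between different parts follow a known rule. Moreover, every vertex of $G$ can tell which part it would belong to (Section~\ref{sec:locating}). Then either many pairs of vertices of $G$ violate the rule, so that few subsets are possible, or few do, and the parts can be treated independently.

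Several ingredients have well-known ancestors. The branching in Section~\ref{sec:nolocating} is in the style of the container algorithm of Kleitman and Winston \cite{KleitmanW82}. Related arguments were used for exact algorithms by Pilipczuk and Pilipczuk \cite{PilipczukP12} and by Zamir \cite{Zamir23}. Gaining an exponential factor from many local configurations of bounded size is familiar from algorithms for graphs of bounded degree \cite{BjorklundHKK10}. Individualizing a few vertices in order to identify the others, or to reduce degrees, is a classical technique in isomorphism testing \cite{Babai80,ZemlyachenkoKT85}. Our Lemma~\ref{le:split} is a variant of Hopcroft's smaller-half argument \cite{Hopcroft71}.

\section{Preliminaries}

Graphs are finite, simple and undirected. We write $N(v)$ for the neighborhood of $v$, $G[X]$ for the subgraph induced by $X$, and $X+v$ for $X\cup\{v\}$. A vertex $z$ \emph{distinguishes} two other vertices if it is adjacent to exactly one of them. An \emph{embedding} of $F$ into $G$ is an injection $V(F)\to V(G)$ that preserves adjacency and non-adjacency. An \emph{induced copy} of $F$ is a set $X\subseteq V(G)$ with $G[X]\cong F$. The number of embeddings is the number of induced copies times the number of automorphisms of $F$.

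Throughout, $n$ is an upper bound on the number of vertices of all graphs under consideration. We assume that $n$ is large in terms of the constants involved, since otherwise brute force takes constant time. Logarithms are binary and $h$ is the binary entropy function. For $0<\beta\le 1/2$, a set with at most $n$ elements has at most $2^{h(\beta)n}$ subsets of size at most $\beta n$. We use the random access model, so a sorted table with $2^{\cO(n)}$ entries of polynomial length can be searched in polynomial time.

In a \emph{labeled graph} every vertex carries a string of length $n^{\cO(1)}$, and isomorphisms must preserve these strings. A \emph{canonical form} assigns to each graph an isomorphic graph, in such a way that isomorphic graphs are assigned the same graph. We need the following results, which carry over to labeled graphs by the standard encoding of labels with gadgets.

\begin{theorem}[Babai \cite{Babai19}; Mathon \cite{Mathon79}]\label{th:canon}
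A canonical form of graphs can be computed in quasipolynomial time. Counting the isomorphisms between two graphs reduces in polynomial time to testing isomorphism.
\end{theorem}

Thus each of these operations takes time $2^{o(n)}$, and we use them without further comment. We also use that a maximum independent set can be found in time $\cO(2^{n/3})$ \cite{TarjanT77}.

Let $\cP$ and $\cP'$ be partitions of the same set such that $\cP'$ refines $\cP$. Inside each class of $\cP$ choose a largest class of $\cP'$, breaking ties by a fixed rule. We denote by $W(\cP,\cP')$ the set of elements outside the chosen classes. Two properties are immediate.
\begin{itemize}
\item[(W1)] If $x\in W(\cP,\cP')$, then the class of $x$ in $\cP'$ is contained in $W(\cP,\cP')$, and it is at most half as large as the class of $x$ in $\cP$.
\item[(W2)] If $x,y\notin W(\cP,\cP')$ are in the same class of $\cP$, then they are in the same class of $\cP'$.
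\end{itemize}

\begin{lemma}\label{le:split}
Let $\cP_0,\dots,\cP_m$ be partitions of a set with at most $n$ elements, each refining the previous one, and let $W_j=W(\cP_{j-1},\cP_j)$. Then $\sum_{j=1}^m\sqrt{|W_j|}\le 4n$.
\end{lemma}
\begin{proof}
Fix an element $x$ and consider the indices $j$ with $x\in W_j$ in decreasing order. By (W1), the sizes of the classes of $x$ in the corresponding partitions $\cP_j$ are at least $1,2,4,\dots$, and each of these classes is contained in its set $W_j$. Therefore
\[
\sum_{j\colon x\in W_j}|W_j|^{-1/2}\le\sum_{i\ge0}2^{-i/2}<4 .
\]
Summing over all $x$ gives the claim.
\end{proof}

\section{Patterns without small locating sets}\label{sec:nolocating}

In this section we show that one family of exponentially fewer than $2^n$ vertex sets accounts for all patterns that have no small locating set.

\begin{theorem}\label{th:nolocating}
For every $0<\alpha\le 1/10$ there is $\eta>0$ with the following property. Given a graph $G$, one can compute in time $\cO(2^{(1-\eta)n})$ a family $\cX$ of subsets of $V(G)$ with positive integer weights, such that for every graph $F$ with no locating set of size at most $\alpha n$, the number of induced copies of $F$ in $G$ equals the total weight of the sets $X\in\cX$ with $G[X]\cong F$.
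\end{theorem}
\begin{proof}
Put $D=\lceil 64/\alpha^2\rceil$, $b=\lceil 12D/\alpha\rceil$ and $m=\lceil n/2\rceil$. For $I\subseteq V(G)$, let $\cP_I$ be the partition of $V(G)$ in which $u$ and $v$ share a class if and only if $N(u)\cap I=N(v)\cap I$.

\step{Step 1: Branching.}
We build a binary tree whose nodes are pairs $(I,U)$ of disjoint vertex sets. Such a node \emph{represents} the sets $X$ with $I\subseteq X\subseteq I\cup U$. The root is $(\emptyset,V(G))$. A vertex $v\in U$ is \emph{heavy} at $(I,U)$ if $|W(\cP_I,\cP_{I+v})|\ge D$. If a node has depth less than $m$ and has a heavy vertex, we pick one such vertex $v$ and create the children $(I+v,U\sm\{v\})$ and $(I,U\sm\{v\})$. All other nodes are leaves.

The tree has $\cO(2^{n/2})$ nodes. Every subset of $V(G)$ is represented by exactly one leaf, so the sum of $2^{|U|}$ over the leaves is at most $2^n$. Lemma~\ref{le:split}, applied along the path from the root, gives $|I|\sqrt D\le4n$. Thus $|I|\le\alpha n/2$ at every node.

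A leaf of depth $m$ is determined by a binary string of length $m$ with at most $\alpha n/2\le m/10$ ones. Hence these leaves represent at most $2^{h(1/10)m}\cdot2^{n-m}\le2^{0.74n}$ sets in total. We put all these sets into $\cX$ with weight $1$.

Every other leaf $(I,U)$ has no heavy vertex. Let $U'$ be the set of vertices of $U$ that share their class of $\cP_I$ with another vertex of $U$. Suppose that $|U'|\le\alpha n/2$. For every set $X$ represented by the leaf, $I\cup(X\cap U')$ is a locating set of $G[X]$ of size at most $\alpha n$. So the leaf represents no copy of a relevant pattern, and we discard it.

\step{Step 2: Exchanging vertices.}
It remains to handle a leaf with no heavy vertex and with $|U'|>\alpha n/2$. Choose at least $|U'|/3>\alpha n/6$ disjoint pairs $\{u_i,v_i\}\subseteq U'$, each contained in a class of $\cP_I$. The \emph{block} $B_i$ consists of $u_i$, $v_i$ and all vertices of $U$ that distinguish them.

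If $w\in U$ distinguishes $u_i$ and $v_i$, then by (W2) at least one of these two vertices is in $W(\cP_I,\cP_{I+w})$. As $w$ is not heavy, it distinguishes at most $D-1$ of the pairs, and so it lies in at most $D$ blocks. It follows that $\sum_i|B_i|\le Dn$. Hence at most $Dn/b\le\alpha n/12$ blocks have more than $b$ vertices, and at least $\alpha n/12$ blocks have at most $b$ vertices. Each of the latter meets at most $bD$ blocks, including itself. We can therefore greedily select pairwise disjoint blocks, say $B_1,\dots,B_p$, each of size at most $b$, with $p\ge\alpha n/(12bD)$.

Let $X$ be represented by the leaf and suppose that $X\cap B_i=\{v_i\}$. No vertex of $I$ and no vertex of $U\sm B_i$ distinguishes $u_i$ and $v_i$. So replacing $v_i$ by $u_i$ gives a set that is represented by the same leaf and induces an isomorphic graph. Call a represented set $X$ \emph{reduced} if $X\cap B_i\ne\{v_i\}$ for all $i\le p$. Since the blocks are disjoint, performing all possible replacements turns each represented set into a reduced one. A reduced set $X$ arises in this way from exactly $2^j$ sets, where $j$ is the number of indices $i\le p$ with $X\cap B_i=\{u_i\}$. We put every reduced set into $\cX$ with this weight $2^j$. The family $\cX$ now has the required counting property.

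The leaf has at most $2^{|U|}(1-2^{-b})^p$ reduced sets, and they can be listed block by block in polynomial time per set. Summing over the leaves, the total running time is
\[
\Bigl(2^{0.74n}+2^n\,(1-2^{-b})^{\alpha n/(12bD)}\Bigr)\cdot n^{\cO(1)} ,
\]
which is $\cO(2^{(1-\eta)n})$ for some $\eta>0$ depending only on $\alpha$.
\end{proof}

\section{Patterns with small locating sets}\label{sec:locating}

In this section we prove the decomposition theorem. The decomposition will be described by a small object, called a frame, which has the same meaning in the pattern and in the host. We begin with the definitions.

Let $G$ be a graph, let $T,L\subseteq V(G)$, and let $\ell$ be an ordering of $L$. The \emph{type} of a vertex $v$ is the canonical form of the graph $G[T\cup L\cup\{v\}]$ in which the label of each vertex records whether it is in $T$, its position in $\ell$ if it is in $L$, and whether it equals $v$. Thus two vertices $u,v$ of $G$ have the same type if and only if there is an isomorphism
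\[
G[T\cup L\cup\{u\}]\to G[T\cup L\cup\{v\}]
\]
that maps $u$ to $v$, maps $T$ onto $T$, and fixes every vertex of $L$. We denote the partition of $V(G)$ into types by $\cP(T,L)$. It does not depend on $\ell$.

\begin{lemma}\label{le:types}
Let $T\subseteq V(G)$ and $L\subseteq L'\subseteq V(G)$.
\begin{enumerate}
\item[\rm(i)] $T$ is a union of classes of $\cP(T,L)$, and every vertex of $L$ forms a class by itself.
\item[\rm(ii)] $\cP(T,L')$ refines $\cP(T,L)$.
\item[\rm(iii)] An automorphism of $G[T\cup L']$ that maps $T$ onto $T$ and fixes every vertex of $L$ maps each vertex to a vertex of the same class of $\cP(T,L)$.
\item[\rm(iv)] Two vertices of the same class of $\cP(T,L)$ have the same neighbors in $L$, and the same number of neighbors in every class $Q\subseteq T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is immediate. For (ii) and (iii), restrict the given isomorphism to $T\cup L\cup\{u\}$, where $u$ is the vertex in question. For (iv), let $f$ be an isomorphism witnessing that $u$ and $v$ have the same type. It fixes every vertex of $L$. Its restriction to $T\cup L$ is an automorphism, so $f(Q)=Q$ by (iii). Hence $f$ maps $N(u)\cap Q$ onto $N(v)\cap Q$.
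\end{proof}

The \emph{ambiguity} $\amb(T,L)$ is the number of permutations of $L$ that extend to an automorphism of $G[T\cup L]$ mapping $T$ onto $T$. Let $T',L'$ be vertex sets in a graph $G'$, and let $\ell'$ be an ordering of $L'$. An ordering $\ell$ of $L$ \emph{matches} $\ell'$ if some isomorphism $G[T\cup L]\to G'[T'\cup L']$ maps $T$ onto $T'$ and $\ell$ to $\ell'$. The number of orderings that match $\ell'$ is either $0$ or $\amb(T,L)$. One isomorphism test of labeled graphs decides whether a given prefix extends to a matching ordering. So backtracking lists all matching orderings with delay $2^{o(n)}$.

\medskip
Fix a constant $0<\beta\le1/10$ and put
\[
q=\lceil2/\beta\rceil,\qquad \rho=3h(\beta)+2\beta\log(q+1)+\beta .
\]
Note that $\rho$ tends to $0$ with $\beta$. A \emph{frame} of $G$ is a tuple $\Phi=(T,L,R,s)$ such that
\begin{itemize}
\item $T,L,R\subseteq V(G)$ have at most $\beta n$ vertices each, and $\amb(T,L)\le2^{\beta n}$;
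\item every class of $\cP(T,L)$ contains at most one vertex of $R$;
\item $s$ is a function from $T\cup R$ to $\{0,1,\dots,q\}$.
\end{itemize}
A graph has at most $2^{(\rho-\beta)n}$ frames, and they can be listed in time $2^{\rho n+o(n)}$.

A frame divides all of $V(G)$ into \emph{sides} $0,1,\dots,q$, as follows. If the class of $v$ contains a vertex of $R$, we call this vertex the \emph{representative} $r(v)$ of $v$. We extend $s$ to the vertices $v\notin T\cup R$ by putting $s(v)=0$ if $v$ has no representative, and otherwise
\begin{equation}\label{eq:side}
s(v)=\min\bigl(\{s(r(v))\}\cup\{s(t): t\in T \text{ distinguishes } v \text{ and } r(v)\}\bigr).
\end{equation}
Side $i$ is the set of vertices $v$ with $s(v)=i$. Two distinct vertices $u,v$ with $s(u)\le s(v)$ are \emph{in conflict} if one of the following holds.
\begin{itemize}
\item[(C1)] $s(u)=s(v)=0$, and $u$ and $v$ have the same type.
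\item[(C2)] $s(u)<s(v)$, and exactly one of the statements ``$u$ is adjacent to $v$'' and ``$v$ has a representative and $u$ is adjacent to $r(v)$'' is true.
\end{itemize}
A vertex set is \emph{conflict-free} if no two of its vertices are in conflict. Sides and conflicts do not depend on an ordering of $L$.

Given also an ordering $\ell$ of $L$, we define the \emph{label} of a vertex $v$ to consist of four items: the type of $v$, the side $s(v)$, whether $v\in R$, and the set of types of the vertices in $N(v)\cap R$.

\begin{lemma}\label{le:frames}
Let $\Phi=(T,L,R,s)$ be a frame of $F$ and let $\ell$ be an ordering of $L$.
\begin{enumerate}
\item[\rm(a)] If $\varphi$ is an embedding of $F$ into $G$, then the image $\varphi(\Phi)$ is a frame of $G$. When $G$ is labeled using $\varphi(\Phi)$ and $\varphi(\ell)$, the embedding $\varphi$ preserves labels.
\end{enumerate}
Now let $G$ be labeled using any frame $\Phi'=(T',L',R',s')$ and any ordering $\ell'$ of $L'$.
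\begin{enumerate}
\item[\rm(b)] If $\varphi$ is a label-preserving embedding of $F$ into $G$ and $|T|=|T'|$, $|L|=|L'|$, $|R|=|R'|$, then $\varphi(\Phi)=\Phi'$ and $\varphi(\ell)=\ell'$.
\item[\rm(c)] A label-preserving embedding maps conflict-free sets to conflict-free sets.
\item[\rm(d)] Let $X\subseteq V(F)$ and $Y\subseteq V(G)$ be conflict-free. If a label-preserving injection $X\to Y$ preserves adjacency and non-adjacency within each side, then it is an embedding of $F[X]$ into $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
The conditions defining a frame refer only to the subgraph induced by $T\cup L\cup R$. The label of $v$ is determined by the frame, the ordering, and the subgraph induced by $T\cup L\cup R\cup\{v\}$. This gives (a). The label of a vertex records its membership in $T$ and in $R$, its position in $\ell$, and its side, which gives (b).

The second statement in (C2) holds if and only if the type of $v$ belongs to the last item of the label of $u$. So whether two vertices are in conflict is determined by their labels and their adjacency, which gives (c). For the same reason, the adjacency of two vertices that lie on different sides and are not in conflict is determined by their labels. This gives (d).
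\end{proof}

A frame of $F$ is \emph{good} if $V(F)$ is conflict-free and each of the sides $1,\dots,q$ has at most $\beta n$ vertices. Side $0$ may be large, but by (C1) its vertices then have pairwise different types. We can now state the decomposition theorem.

\begin{theorem}\label{th:decomp}
For every $0<\beta\le1/10$ there is $0<\alpha\le1/10$ such that, for $n\ge4/\beta$, every graph $F$ with at most $n$ vertices and with a locating set of size at most $\alpha n$ has a good frame.
\end{theorem}
\begin{proof}
Put $K=\lceil16/\beta\rceil$, and choose $0<\alpha\le\beta/3$ so small that
\begin{equation}\label{eq:alpha}
\Bigl(\frac{4K^{1/4}}{3\alpha}\Bigr)^{12\alpha}\le2^{\beta}.
\end{equation}
Let $T$ be a locating set of $F$ with $|T|\le\alpha n$. We write $\cP(L)$ for $\cP(T,L)$, and $\tau(L)$ for the number of classes of $\cP(L)$ contained in $T$. The function $\tau$ is monotone and is bounded by $|T|$.

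We first observe that
\begin{equation}\label{eq:tau}
\text{if the class of $z$ in $\cP(L)$ has at least two vertices, then $\tau(L+z)>\tau(L)$.}
\end{equation}
For $z\in T$ this follows from Lemma~\ref{le:types}(i) and (ii). Let $z\notin T$, and let $z'$ be another vertex of its class. Then $z'\notin T$. As $T$ is locating, $z$ and $z'$ have different neighborhoods in some class $Q\subseteq T$. By Lemma~\ref{le:types}(iv), they have equally many neighbors in $Q$. Hence $z$ has both a neighbor and a non-neighbor in $Q$, and these lie in different classes of $\cP(L+z)$. This proves~\eqref{eq:tau}.

\step{Step 1: Choosing $L$.}
For a set $L$ and a sequence of vertices $(z_1,\dots,z_k)$, where $k\ge1$ and repetitions are allowed, put
\[
L_0=L,\qquad L_j=L_{j-1}+z_j,\qquad W_j=W(\cP(L_{j-1}),\cP(L_j))\qquad(1\le j\le k).
\]
The sequence is a \emph{chain from $L$} if $z_{j+1}\in W_j$ for all $j<k$. In a chain, by (W1), the class of $z_{j+1}$ in $\cP(L_{j-1})$ has at least two vertices. By~\eqref{eq:tau},
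\[
\tau(L_{j+1})\ge\tau(L_{j-1}+z_{j+1})>\tau(L_{j-1}).
\]
Thus $\tau(L_k)\ge\tau(L)+\lfloor k/2\rfloor$. In particular, chains have length at most $2|T|+1$.

We call a chain \emph{profitable} if $k\ge2$ and the class of $z_1$ in $\cP(L)$ has size at most
\[
\prod_{j=1}^{k-1}\bigl(K|W_j|\bigr).
\]
Start with $L=\emptyset$. As long as there is a profitable chain from $L$, choose one and add its vertices to $L$. A profitable chain of length $k$ increases $\tau$ by at least $\lfloor k/2\rfloor\ge k/3$. So the process stops, and the total length of the chosen chains is at most $3|T|\le3\alpha n$. From now on $L$ denotes the final set. We have $|L|\le3\alpha n\le\beta n$.

Let us bound $\amb(T,L)$. Let $y_1,\dots,y_m$ be the concatenation of the chosen chains, and let $P_i$ be the class of $y_i$ in $\cP(\{y_1,\dots,y_{i-1}\})$. Suppose that $f$ and $g$ are automorphisms of $F[T\cup L]$ that map $T$ onto $T$ and agree on $y_1,\dots,y_{i-1}$. Then $g^{-1}(f(y_i))\in P_i$ by Lemma~\ref{le:types}(iii). So once the images of $y_1,\dots,y_{i-1}$ are fixed, there are at most $|P_i|$ possible images of $y_i$. Consequently,
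\[
\amb(T,L)\le\prod_{i=1}^m|P_i| .
\]

Consider the factors contributed by one chain. The factor of $z_1$ is at most $\prod_{j<k}(K|W_j|)$, because the chain is profitable. The factor of $z_{j+1}$ is at most $|W_j|$, by (W1). The chain therefore contributes at most $\prod_{j<k}(K|W_j|^2)$. Let $a_1,\dots,a_p$ be the numbers $|W_j|$ with $j<k$, collected over all chosen chains. Then $p\le3\alpha n$, and $\sum_i\sqrt{a_i}\le4n$ by Lemma~\ref{le:split}. If $p=0$, then $L=\emptyset$ and the ambiguity is $1$. Otherwise, the inequality of arithmetic and geometric means gives
\[
\amb(T,L)\le K^p\Bigl(\prod_{i=1}^p\sqrt{a_i}\Bigr)^4
\le\Bigl(\frac{4K^{1/4}n}{p}\Bigr)^{4p}
\le\Bigl(\frac{4K^{1/4}}{3\alpha}\Bigr)^{12\alpha n}\le2^{\beta n}.
\]
Here we used that $x\mapsto(4K^{1/4}n/x)^{4x}$ is increasing for $0<x\le n$, and then~\eqref{eq:alpha}.

\step{Step 2: Small closed sets.}
In the rest of the proof, a class means a class of $\cP(L)$ and a chain means a chain from $L$. No chain is profitable. We call a set $A\subseteq V(F)$ \emph{closed} if no vertex of $A$ distinguishes two vertices that lie outside $A$ and belong to the same class. A union of closed sets is closed. We prove three claims.

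\smallskip
\emph{Claim 1. Every class has either one vertex or more than $K$ vertices.}
Suppose that $z_1$ is in a class of size between $2$ and $K$. This class is split in $\cP(L+z_1)$, so $W_1\ne\emptyset$. Any $z_2\in W_1$ gives a profitable chain $(z_1,z_2)$, a contradiction.

\smallskip
\emph{Claim 2. The union $A_0$ of all one-vertex classes is closed.}
Suppose that $z_1\in A_0$ distinguishes two vertices of the same class. By Lemma~\ref{le:types}(iv), this class is split in $\cP(L+z_1)$. Again $W_1\ne\emptyset$, and any $z_2\in W_1$ gives a profitable chain.

\smallskip
\emph{Claim 3. Every vertex $z$ lies in a closed set of size at most $\beta n/2$.}
Let $Z$ be the set of last vertices of the chains that start with $z$. The chain $(z)$ shows that $z\in Z$.

To see that $Z$ is closed, let $x,y\notin Z$ be in the same class, and let $(z_1,\dots,z_k)$ be a chain with $z_1=z$. For each $j\le k$, every vertex of $W_j$ extends $(z_1,\dots,z_j)$ to a chain. Hence $W_j\subseteq Z$, and $x,y\notin W_j$. By (W2) and induction on $j$, the vertices $x$ and $y$ are in the same class of $\cP(L_k)$. Since $z_k\in L_k$, it does not distinguish them.

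To bound $|Z|$, generate a random chain as follows. Start with $(z)$. Having reached $(z_1,\dots,z_j)$, toss a fair coin. If it shows heads and $W_j\ne\emptyset$, append a uniformly random vertex of $W_j$, and otherwise stop. Consider a chain of length $k\ge2$ that starts with $z$. It is not profitable, so $\prod_{j<k}(K|W_j|)<n$. The probability that the experiment ends with exactly this chain is at least
\[
\frac12\prod_{j<k}\frac1{2|W_j|}
=\frac12\Bigl(\frac K2\Bigr)^{k-1}\prod_{j<k}\frac1{K|W_j|}>\frac{K}{4n}.
\]
So there are at most $4n/K\le\beta n/4$ such chains, and $|Z|\le1+\beta n/4\le\beta n/2$. This proves Claim~3.

\step{Step 3: Building the frame.}
We construct closed sets
\[
A_0\subseteq A_1\subseteq\dots\subseteq A_q=V(F)\qquad\text{with}\qquad|A_i\sm A_{i-1}|\le\beta n .
\]
To obtain $A_i$ from $A_{i-1}$, add closed sets from Claim~3 one by one, until at least $\beta n/2$ new vertices have been added or all vertices are covered. Since $q\ge2/\beta$, we have $A_q=V(F)$. Let $\sigma(v)$ be the least $i$ with $v\in A_i$.

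From every class with at least two vertices choose one vertex with the largest value of $\sigma$, and let $R$ be the set of chosen vertices. By Claim~1, $|R|\le n/K\le\beta n$. Let $s$ be the restriction of $\sigma$ to $T\cup R$. Then $\Phi=(T,L,R,s)$ is a frame. A vertex $v$ has a representative if and only if $\sigma(v)\ge1$, and in this case $\sigma(r(v))\ge\sigma(v)$.

We claim that the extension of $s$ to $V(F)$ equals $\sigma$. Let $v\notin T\cup R$. If $v$ has no representative, then $s(v)=0=\sigma(v)$. Otherwise put $r=r(v)$ and $j=\sigma(v)\ge1$. Both $v$ and $r$ lie outside the closed set $A_{j-1}$, so no vertex of $A_{j-1}$ distinguishes them. Hence the minimum in~\eqref{eq:side} is at least $j$. If $\sigma(r)=j$, then it equals $j$.

If $\sigma(r)>j$, we must show that some vertex of $T\cap A_j$ distinguishes $v$ and $r$. Suppose not, and let $Q\subseteq T$ be a class. The vertices $v$ and $r$ have the same neighbors in $Q\cap A_j$. By Lemma~\ref{le:types}(iv), they have equally many neighbors in $Q$, and hence equally many in $Q\sm A_j$. Since $A_j$ is closed and contains $v$, the vertex $v$ is adjacent to all or none of the vertices of $Q\sm A_j$. It follows that $v$ and $r$ have the same neighbors in $Q\sm A_j$ too. This holds for every $Q$, so $N(v)\cap T=N(r)\cap T$. But $v$ and $r$ are distinct vertices outside the locating set $T$, a contradiction. Thus $s=\sigma$.

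Each side $i\ge1$ is therefore $A_i\sm A_{i-1}$ and has at most $\beta n$ vertices. Side $0$ is $A_0$, whose vertices have pairwise different types, so (C1) never holds. Finally, let $s(u)=i<s(v)$. Then $v$ has a representative, and both $v$ and $r(v)$ lie outside the closed set $A_i$, which contains $u$. So $u$ is adjacent to $v$ if and only if it is adjacent to $r(v)$, and (C2) never holds. The frame $\Phi$ is good.
\end{proof}

\section{Induced subgraph isomorphism}\label{sec:isi}

By Lemma~\ref{le:frames}, an embedding of a pattern with a good frame has a conflict-free image with respect to some frame of the host. We now examine the conflict-free sets of the host.

Let $0<\gamma\le1/3$ be a constant, and choose $\beta$ so small that $\rho\le\gamma/10$. For every frame of $G$ we fix an ordering of its set $L$, and a maximal matching $M$ in the graph formed by the pairs in conflict. The frame is \emph{dense} if $|M|\ge\gamma n$, and \emph{sparse} otherwise.

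\begin{lemma}\label{le:dense}
\begin{enumerate}
\item[\rm(a)] All pairs $(\Phi,X)$, where $\Phi$ is a dense frame of $G$ and $X$ is conflict-free with respect to $\Phi$, can be listed in time $\cO(2^{(1-0.3\gamma)n})$.
\item[\rm(b)] Given a sparse frame of $G$, one can list in time $2^{2\gamma n+o(n)}$ at most $2^{2\gamma n}$ pairs $(J,Y)$ of vertex sets, such that every $Y$ is conflict-free and every conflict-free set $X$ satisfies $J\subseteq X\subseteq Y$ for exactly one of the pairs.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A conflict-free set contains no edge of $M$. For a dense frame there are at most $2^n(3/4)^{\gamma n}\le2^{(1-0.41\gamma)n}$ sets containing no edge of $M$. We list them and test each one. Over all frames this takes time $2^{(1-0.41\gamma+\rho)n+o(n)}$.

(b) Let $C$ be the set of vertices covered by $M$, so $|C|<2\gamma n$. Since $M$ is maximal, $V(G)\sm C$ is conflict-free. For every conflict-free $J\subseteq C$, let $Y$ consist of $J$ and all vertices outside $C$ that are in conflict with no vertex of $J$. Then $Y$ is conflict-free and $Y\cap C=J$. A conflict-free set $X$ satisfies $J\subseteq X\subseteq Y$ if and only if $J=X\cap C$.
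\end{proof}

We call the pairs $(J,Y)$ from part (b) the \emph{intervals} of the sparse frame.

\begin{theorem}\label{th:query}
For every $\delta>0$ there is $\eps>0$ such that a graph $G$ with at most $n$ vertices can be preprocessed in time $\cO((2-\eps)^n)$ to support the following queries. Given any graph $F$ with at most $n$ vertices, one can count the induced copies of $F$ in $G$, and find one if it exists, in time $\cO(2^{\delta n})$.
\end{theorem}
\begin{proof}
We may assume that $\delta\le1$. Put $\gamma=\delta/3$, choose $\beta$ as above, and let $\alpha$ be given by Theorem~\ref{th:decomp}.

\step{Step 1: Preprocessing.}
Compute the family $\cX$ of Theorem~\ref{th:nolocating}. Build a sorted table that stores, for each canonical form of a graph $G[X]$ with $X\in\cX$, the total weight of the sets having this form.

Next list all frames of $G$ with their fixed orderings and matchings. For each dense frame, label $G$ using the frame and its ordering. Build a sorted table that stores, for each canonical form of a labeled graph $G[X]$ with $X$ conflict-free, the number of conflict-free sets having this form. Here $G[X]$ inherits its labels from $G$.

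In all tables we keep one witness $X$ for each entry. By Theorem~\ref{th:nolocating} and Lemma~\ref{le:dense}(a), the preprocessing takes time $\cO((2-\eps)^n)$ for some $\eps>0$ depending only on $\delta$.

\step{Step 2: Answering a query.}
List the frames of $F$ and test whether one of them is good. This takes time $2^{\rho n+o(n)}$. If none is good, then by Theorem~\ref{th:decomp} the graph $F$ has no locating set of size at most $\alpha n$, and we read the answer from the first table.

Otherwise fix a good frame $\Phi=(T,L,R,s)$ of $F$. Consider all pairs $(\Phi',\ell)$, where
\begin{itemize}
\item $\Phi'=(T',L',R',s')$ is a frame of $G$ with $|T'|=|T|$, $|L'|=|L|$ and $|R'|=|R|$, and
\item $\ell$ is an ordering of $L$ that matches the fixed ordering $\ell'$ of $L'$.
\end{itemize}
Since $\amb(T,L)\le2^{\beta n}$, there are at most $2^{\rho n}$ such pairs, and they can be listed in time $2^{\rho n+o(n)}$. For each pair, label $F$ using $\Phi$ and $\ell$, and label $G$ using $\Phi'$ and $\ell'$. Let $e(\Phi',\ell)$ be the number of label-preserving embeddings of $F$ into $G$.

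By Lemma~\ref{le:frames}(a), an embedding $\varphi$ is counted for the pair with $\Phi'=\varphi(\Phi)$ and $\ell=\varphi^{-1}(\ell')$. By Lemma~\ref{le:frames}(b), it is counted for no other pair. So the sum of the numbers $e(\Phi',\ell)$, divided by the number of automorphisms of the unlabeled graph $F$, is the number of induced copies.

It remains to compute $e(\Phi',\ell)$. By Lemma~\ref{le:frames}(c), the image of every label-preserving embedding is conflict-free. If $\Phi'$ is dense, we look up the labeled graph $F$ in the table of $\Phi'$, and multiply the stored number by the number of label-preserving automorphisms of $F$. An absent entry counts as $0$.

If $\Phi'$ is sparse, we go through its intervals $(J,Y)$ and count the label-preserving embeddings whose image $X$ satisfies $J\subseteq X\subseteq Y$. Let $V_i$, $J_i$ and $Y_i$ be the parts of $V(F)$, $J$ and $Y$ on side $i$. By Lemma~\ref{le:frames}(d), the number we want is $\prod_{i=0}^q e_i$, where $e_i$ is the number of label-preserving embeddings of $F[V_i]$ into $G[Y_i]$ whose image contains $J_i$. The vertices of $Y_0$ have pairwise different labels by (C1). So there is at most one label-preserving map $V_0\to Y_0$, and $e_0$ is computed in polynomial time. For $i\ge1$ we have $|V_i|\le\beta n$. We compute $e_i$ by trying the at most $2^{h(\beta)n}$ possible images and counting the isomorphisms onto each.

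The total time for the query is
\[
2^{(\rho+2\gamma+h(\beta))n+o(n)}\le2^{2.2\gamma n+o(n)}=\cO(2^{\delta n}).
\]
If the count is positive, a copy is given either by a stored witness or by the images found on the sides of an interval with a nonzero product.
\end{proof}

Taking $\delta=1/2$ and asking a single query, we obtain our first main result.

\begin{corollary}\label{cor:isi}
There is an absolute constant $\eps>0$ such that \textsc{Induced Subgraph Isomorphism} can be solved in time $\cO((2-\eps)^n)$ on $n$-vertex host graphs, for arbitrary patterns. The induced copies of the pattern can be counted within the same time.
\end{corollary}

For every $c<2$, choosing $\delta$ with $c\cdot2^\delta<2$ gives a bound of the same form for a list of $c^n$ patterns. This has the following consequence for graph classes, which need not be hereditary.

\begin{corollary}\label{cor:class}
Let $\cC$ be a graph class that can be recognized in polynomial time. Suppose that for some $1\le c<4$ one can list, in time $\cO(c^k)$, a family of $k$-vertex graphs that includes an isomorphic copy of every $k$-vertex member of $\cC$. Then there is $\eps>0$ such that a maximum induced subgraph of an $n$-vertex graph that belongs to $\cC$ can be found in time $\cO((2-\eps)^n)$.
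\end{corollary}
\begin{proof}
Choose $0<\xi<1/2$ and $\delta>0$ with $c^{1/2+\xi}\cdot2^\delta<2$. There are at most $2^{h(1/2-\xi)n}$ vertex sets of size greater than $(1/2+\xi)n$, and we test them directly. For each $k\le(1/2+\xi)n$, we submit every listed graph that belongs to $\cC$ as a query to the algorithm of Theorem~\ref{th:query}.
\end{proof}

For example, Corollary~\ref{cor:class} applies to every class of forests that can be recognized in polynomial time. Up to isomorphism there are $\cO(2.96^k)$ forests on $k$ vertices \cite{Otter48}. They can be listed in time $\cO(3^k)$ by repeatedly adding a vertex of degree at most one and removing duplicates.

\section{Maximum common induced subgraph}\label{sec:mcis}

In this section the pattern is unknown, so we cannot compute its frame. Instead we guess the images of the frame in both input graphs.

\begin{theorem}\label{th:mcis}
There is an absolute constant $\eps>0$ such that a maximum common induced subgraph of two graphs $G_1$ and $G_2$, each with at most $n$ vertices, can be found in time $\cO((2-\eps)^n)$.
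\end{theorem}
\begin{proof}
Put $\gamma=1/20$, choose $\beta$ with $\rho\le\gamma/10$, and let $\alpha$ be given by Theorem~\ref{th:decomp}. Frames, dense frames and intervals in this proof refer to these constants. The algorithm records common induced subgraphs in two steps and returns the largest one recorded.

\step{Step 1: Explicit candidates.}
For $j=1,2$, let $\cZ_j$ consist of the family of Theorem~\ref{th:nolocating} for $G_j$, together with all sets that are conflict-free with respect to some dense frame of $G_j$. By Theorem~\ref{th:nolocating} and Lemma~\ref{le:dense}(a), there is an absolute constant $\eta>0$ such that both families can be listed in time $\cO(2^{(1-\eta)n})$.

We preprocess $G_1$ and $G_2$ by Theorem~\ref{th:query} with $\delta=\eta/2$, using that theorem as a black box with its own constants. For each $j$ and each $X\in\cZ_j$, we ask whether $G_j[X]$ is an induced subgraph of the other graph, and record it if so. The queries take time $\cO(2^{(1-\eta/2)n})$ in total.

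\step{Step 2: Pairs of sparse frames.}
We go through all choices of
\begin{itemize}
\item a sparse frame $\Phi_1$ of $G_1$ and a sparse frame $\Phi_2$ of $G_2$;
\item an ordering $\ell_1$ for $\Phi_1$ that matches the fixed ordering $\ell_2$ for $\Phi_2$;
\item an interval $(J_1,Y_1)$ of $\Phi_1$ and an interval $(J_2,Y_2)$ of $\Phi_2$.
\end{itemize}
There are at most $2^{(2\rho+4\gamma)n}$ choices. For each of them we label $G_j$ using $\Phi_j$ and $\ell_j$, and let $Y_j^i$ be the part of $Y_j$ on side $i$.

For each $i\ge1$ we find a largest common labeled induced subgraph of $G_1[Y_1^i]$ and $G_2[Y_2^i]$ among those with at most $\beta n$ vertices. This takes time $2^{h(\beta)n+o(n)}$, by sorting the canonical forms of all induced subgraphs of this size.

For $i=0$ we find a largest common labeled induced subgraph with no restriction on its size. By (C1), a label occurs at most once in each of $Y_1^0$ and $Y_2^0$. Form a graph on the labels that occur in both sets. Join two labels if the corresponding vertices are adjacent in exactly one of $G_1$ and $G_2$. The common labeled induced subgraphs correspond to the independent sets of this graph, so a largest one is found in time $\cO(2^{n/3})$.

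The sets $Y_1$ and $Y_2$ are conflict-free. By Lemma~\ref{le:frames}(d), the union of the $q+1$ isomorphisms we have found is an isomorphism between induced subgraphs of $G_1$ and $G_2$. We record this common subgraph. The whole step takes time $2^{(2\rho+4\gamma+1/3)n+o(n)}=\cO(2^{0.55n})$.

\medskip
To prove correctness, let $F$ be a maximum common induced subgraph, with embeddings $\varphi_1$ into $G_1$ and $\varphi_2$ into $G_2$. If $F$ has no locating set of size at most $\alpha n$, then by Theorem~\ref{th:nolocating} some member of $\cZ_1$ induces a copy of $F$, and Step~1 records it.

Otherwise $F$ has a good frame $\Phi$ by Theorem~\ref{th:decomp}. By Lemma~\ref{le:frames}(a) and (c), $\Phi_j=\varphi_j(\Phi)$ is a frame of $G_j$, and $X_j=\varphi_j(V(F))$ is conflict-free with respect to it. If $\Phi_j$ is dense for some $j$, then $X_j\in\cZ_j$, and again Step~1 records $F$.

If both frames are sparse, consider the choice in Step~2 consisting of $\Phi_1$ and $\Phi_2$, the ordering $\ell_1=\varphi_1(\varphi_2^{-1}(\ell_2))$, and the intervals with $J_j\subseteq X_j\subseteq Y_j$. By Lemma~\ref{le:frames}(a), the isomorphism $\varphi_2\circ\varphi_1^{-1}\colon X_1\to X_2$ preserves labels. Since $\Phi$ is good, its restriction to each side is among the candidates considered for that side. So the subgraph recorded for this choice has at least $|V(F)|$ vertices.
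\end{proof}

\section{Conclusion and open questions}

We have shown that exhaustive search is not optimal for \textsc{Induced Subgraph Isomorphism}, for its counting version, or for \textsc{Maximum Common Induced Subgraph}, whatever the structure of the graphs. All three problems contain \textsc{Clique}, so under the Exponential Time Hypothesis none of them can be solved in time $2^{o(n)}$ \cite{ImpagliazzoPZ01}. What remains open is the base of the exponent. Our main loss is in Theorem~\ref{th:nolocating}, where the saving is only $2^{-\cO(\alpha^{-3})}$ and $\alpha$ is already small. Can \textsc{Induced Subgraph Isomorphism} be solved in time $\cO(1.99^n)$? Can the $2^n$ barrier be broken in polynomial space?

Two extensions also seem interesting. The first is to $r$-uniform hypergraphs for fixed $r\ge3$. The proof of Theorem~\ref{th:decomp} uses that the adjacency between a closed set and the remaining vertices is governed by a partition of the vertices, and for hypergraphs one would have to work with partitions of tuples. The second is to relax the bound $c<4$ in Corollary~\ref{cor:class}. For which classes with $c^k$ non-isomorphic members on $k$ vertices, where $c$ is an arbitrary constant, can a maximum induced subgraph be found faster than $2^n$?

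\end{document}
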